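\documentclass[a4paper, notitlepage]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rb}{\overline{\rho}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theor}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Irreducible components of the eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}
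\begin{abstract}
We determine the non-ordinary irreducible components of the Coleman--Mazur eigencurve of any tame level $\Gamma_0(N)$, for $p\ge 11$ and absolutely irreducible residual representations which are reducible and very generic at $p$. They correspond bijectively to the irreducible components of the big $p$-adic Hecke algebra.

So two classical eigenforms of positive slope lie on one component of the eigencurve whenever their Galois representations allow it. In particular the two refinements of a non-ordinary form always do.
\end{abstract}
\maketitle

\section{Introduction}
The level raising theorems of Newton \cite{N1,N2} and Paulin \cite{Pa} describe points where an old and a new irreducible component of an eigenvariety cross. Behind them lies a question going back to Coleman and Mazur \cite{CM}: what are the irreducible components? There is one evident invariant. Each component maps into an irreducible component of the spectrum of the big Hecke algebra, and this already determines whether it is old or new. We show, for a large class of residual representations, that away from the ordinary locus there is no other invariant.

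Let $p\ge 11$ and let $N$ be prime to $p$. Let $\rb$ be an absolutely irreducible mod $p$ representation of $\mathrm{Gal}(\overline{\Q}/\Q)$ arising from a cusp form on $\Gamma_0(N)$. We assume that the semisimplification of its restriction to inertia at $p$ is
\[\omega^{a+b+1}\oplus\omega^b,\qquad 2\le a\le p-5,\]
where $\omega$ is the mod $p$ cyclotomic character.\footnote{This is the condition `reducible and very generic' of \cite{LTXZ2}. It holds, for example, if $\rb$ comes from an ordinary form of weight between $4$ and $p-3$.} Let $\T$ be the $\rb$-part of the big $p$-adic Hecke algebra of level $\Gamma_0(N)$, with sufficiently large coefficients. Let $\E$ be the locus of positive slope in the $\rb$-part of the eigencurve. Our main result is Theorem \ref{main}, which can be stated as follows.

\begin{theor}
The irreducible components of $\E$ correspond bijectively to those of $\mathrm{Spec}\,\T$. A component of $\E$ corresponds to the unique component of $\mathrm{Spec}\,\T$ containing its image.
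\end{theor}

Nothing is assumed about the structure of $\T$ or of the Galois deformation ring. Surjectivity is the density of the infinite fern, as in Gouv\^ea--Mazur \cite{GM}. The content is injectivity, a Bertini theorem for a curve of infinite degree. It can also be read as a $p$-adic counterpart of Maeda's conjecture.

The closest earlier result is due to Liu, Truong, Xiao and Zhao \cite{LTXZ2}. Under the same hypotheses they prove the ghost conjecture of Bergdall and Pollack \cite{BP}. They deduce that the positive slope spectral curve has at most $m$ components, where $m$ is the multiplicity of $\rb$ in the relevant spaces of forms. This settles the case $m=1$. In general, slopes cannot distinguish one component of multiplicity $m$ from $m$ components of multiplicity one. Their theorem is our main input and the source of our hypotheses. We do not treat $\rb$ which are irreducible at $p$, nor Hilbert modular forms.

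Here is the plan. Let $e$ be the meromorphic function on $\E$ equal to $1$ on one component and $0$ on the others. We show that $e$ has only $n^{1+o(1)}$ poles on the first $n$ sheets of $\E$. As in transcendence proofs, an auxiliary polynomial $t$ of small degree removes them. Next we sum over these sheets, as in Abel's theorem, and apply the maximum principle on weight space. This approximates $te$, times a fixed power of $U_p$, by a function of the Hecke operators, with exponentially small error. Finally we show that a function which is exponentially small on one component is exponentially small on the whole surface cut out by the condition on Sen weights. If two components lay on this surface then $t$ would be exponentially small, which its degree forbids.

\section{Overconvergent forms and the ghost series}

\subsection{Some notation and definitions}
Rigid spaces are taken over $\Cp$, and $v$ is the valuation with $v(p)=1$. Let $K/\Q_p$ be a sufficiently large finite extension, with integers $\OO$. Write $\det\rb=\omega^{h_0-1}$ with $2\le h_0\le p$. Let $\W$ be the disc in weight space containing the weight $h_0$, with coordinate $w=\kappa(\exp p)\exp(-p)-1$ at the character $\kappa$. For $\zeta\in\mu_{p^\infty}$ and $|z|\le1$, let $[\zeta,z]$ be the point with $1+w=\zeta\exp(pz)$. For $z\in(p-1)\Z$ this is weight $1+z$, with a nebentypus depending only on $\zeta$.

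For integers $k\ge0$ put
\[h_k=h_0+(p-1)k,\qquad w_k=[1,h_k-1],\qquad r_k(w)=\max(0,v(w-w_k)-1).\]
The \emph{halo} is the annulus $0<v(w)<1$. For $r>-1$, let $\xi(k,r)$ be the Gauss point of the disc $v(w-w_k)\ge1+r$. For $r<0$ this is the Gauss point of a circle in the halo. If $h\neq0$ is analytic on an annulus about $w_k$, then $r\mapsto v(h(\xi(k,r)))$ is concave and piecewise affine with integer slopes, and the drops in slope count zeros. Assertions at a Gauss point can be checked at a general $\Cp$-point of the corresponding circle.

The algebra $\T$ is generated by the Hecke operators prime to $Np$, acting on cusp forms of all weights. It is reduced and $\OO$-flat, and it carries a deformation of $\rb$. Twist this deformation so that its determinant is the Teichm\"uller lift of $\det\rb$, and let $T\subset\T$ be the closed subalgebra generated by the traces. Twisting of $p$-adic modular forms gives $\T=T[[w]]$. The ring $\T$ is equidimensional of dimension $4$ (see \cite{GM,Bo}, and \cite{Zh} for the general case). So the generic fibre $\X$ of $\mathrm{Spf}\,T$ is a surface, whose irreducible components are indexed by the minimal primes of $\T$ \cite{Con}. It is closed in an open polydisc with coordinates $t_1,\dots,t_g\in T$, each a normalised operator $T_l$ minus a constant.

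We write $U=U_p$. The curve $\E$ is reduced, and is built from $U$ and the operators prime to $Np$ \cite{CM,Bu}. It is closed in $\X\times\W\times\mathbb{G}_m$. Let $\Delta\in\OO(\X)$ be the discriminant of the Sen polynomial \cite{Sen}. By density of classical points, $\E$ maps into the surface
\[Z=\{p^2\Delta=\log(1+w)^2\}\subset\X\times\W,\]
which is the Sen null locus of \cite{GM}.

\subsection{The ghost theorem}
Let $d_k$ and $2c_k$ be the integers called $d^{\mathrm{ur}}$ and $d^{\mathrm{Iw}}$ in \cite{LTXZ1,LTXZ2}, for the weight $h_k$. By \cite[2.12]{LTXZ2},
\[c_k=k+c_0,\qquad d_k=\Big\lfloor\frac{k-\tau_1}{p+1}\Big\rfloor+\Big\lfloor\frac{k-\tau_2}{p+1}\Big\rfloor+2\le c_k,\]
where $c_0\in\{0,1\}$, $\tau_1\ge0$ and $\tau_2-\tau_1\in\{a+2,\,p-1-a\}$. In particular $d_k$ takes each positive value at least four times. Put $d'_k=2c_k-d_k$ and
\[\mu_i(k)=\max(0,\min(i-d_k,\,d'_k-i)),\qquad g_i(w)=\prod_{k\ge0}(w-w_k)^{\mu_i(k)}.\]
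Let $s_i(w)$ be the $i$th slope of the lower convex hull of the points $(i,v(g_i(w)))$. It is positive exactly when $i>i_0$, for some $i_0\in\{0,1\}$. We say that $J\ge i_0$ is a \emph{vertex at $w$} if $J=i_0$ or $s_J(w)<s_{J+1}(w)$.

\begin{theorem}[{\cite[Theorems 1.3 and 1.16]{LTXZ2}}]\label{ghost}
There is an integer $m\ge1$, with $\dim S_{h_k}(\Gamma_0(N))_{\rb}=2mk/(p+1)+O(1)$, such that the positive slopes of $U$ on the $\rb$-part of the overconvergent forms of any weight $w\in\W$ are the $s_i(w)$, $i>i_0$, each repeated $m$ times. Each irreducible component of the positive slope spectral curve has the same slopes, each repeated a number of times which is positive and independent of $i$ and $w$.
\end{theorem}

Each component of $\E$ is finite over a component of the spectral curve, so it too accounts for a fixed positive share of every $s_i(w)$. In particular $\E$ has finitely many components. If $J<J'$ are vertices at every point of an affinoid $\Omega$, then the forms with indices in $(J,J']$ make up a Hecke stable direct summand of the overconvergent forms over $\Omega$. It is projective of rank $m(J'-J)$.

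Put $\sigma_i(w)=v(g_i/g_{i-1})=\sum_k\epsilon_i(k)\,v(w-w_k)$. Here $\epsilon_i(k)$ is $1$ if $d_k<i\le c_k$, is $-1$ if $c_k<i\le d'_k$, and is $0$ otherwise. Thus
\begin{equation}\label{second}
\sigma_{i+1}-\sigma_i=\sum_{d_k=i}v(w-w_k)+\sum_{d'_k=i}v(w-w_k)-2\sum_{c_k=i}v(w-w_k).
\end{equation}
On the halo this is positive, so every index is a vertex there, and
\begin{equation}\label{haloslope}
s_i(w)=\sigma_i(w)=v(w)\big((p-1)^2i/2p+O(1)\big).
\end{equation}

Let $\beta(r)=1-p^{-r-1}$ for integers $r\ge-1$, and extend $\beta$ affinely between integers.

\begin{lemma}\label{ghostsize}
If $-1<r<0$ or $r\in\Z_{\ge0}$, then
\[v(g_i(\xi(k,r)))=\beta(r)\big((p-1)i^2/4+O(i+p^r)\big).\]
\end{lemma}
\begin{proof}
Up to a bounded error on $O(i)$ terms, $k'\mapsto\mu_i(k')$ is the tent function supported on $[(p+1)i/2p,(p+1)i/2]$ with height $(p-1)i/(p+1)$ at $k'=i$. Its sum over a class modulo $p^j$ is therefore $p^{-j}(p-1)^2i^2/4p+O(ip^{-j}+p^j)$. For $r<0$ take $j=0$. For $r\ge0$ sum over $0\le j\le r$.
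\end{proof}

\subsection{The eigencurve over the halo}
Over the halo, $\E$ is the disjoint union of curves $\E_i$, $i>i_0$, of slope $s_i$. Each is finite flat over the halo, of some degree $q_i\le m$, and carries a module of forms of rank $m$. Every component of $\E$ contains a component of every $\E_i$.

\begin{lemma}\label{theta}
Let $\zeta$ have order $p^u>1$, let $j\ge1$, and put $z=(p-1)j$. The forms of index $i$ and weight $[\zeta,-z]$ are isomorphic, as a $T$-module, to those of index $i+2p^uj$ and weight $[\zeta,z]$. The isomorphism multiplies $U$ by $p^z$.
\end{lemma}
\begin{proof}
By Coleman \cite{Co1}, $(q\,d/dq)^z$ identifies the forms of positive slope in the first weight with those of slope greater than $z$ in the second. It commutes with the normalised Hecke operators and multiplies $U$ by $p^z$. So it shifts indices by a constant, and (\ref{haloslope}) determines the constant.
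\end{proof}

Fix $\zeta_p$ of order $p$. Let $K'$ be the compositum of the finitely many extensions of $K(\zeta_p)$ of degree at most $m$. All points of $\E$ over $[\zeta_p,z]$, $z\in\Z_p$, are $K'$-rational. Choose $\alpha_1,\dots,\alpha_g\in\overline{\Z}_p$ such that the reductions of $1,\alpha_1,\dots,\alpha_g$ are linearly independent over the residue field of $K'$. Put
\[y=\sum_\nu\alpha_\nu t_\nu,\qquad\Phi=(1+y)U.\]
The operator $\Phi$ has the same slopes as $U$. For $K'$-points $x,x'$ we have
\begin{equation}\label{sep}
\begin{split}
v(y(x)-y(x'))&=\min_\nu v(t_\nu(x)-t_\nu(x')),\\
v(\Phi(x)-\Phi(x'))&=\min\big(v(U(x)-U(x')),\ v(U(x))+v(y(x)-y(x'))\big).
\end{split}
\end{equation}
Let $\mathfrak{d}_i$ be the discriminant of $\Phi g_{i-1}/g_i$ on $\E_i$ over the halo. It is bounded by $1$. Put $\delta_i=\sup_{r<0}v(\mathfrak{d}_i(\xi(0,r)))$.

\begin{lemma}\label{disc}
\begin{enumerate}
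\item The function $y$ is non-constant on each component of each $\E_i$. For all but countably many $z\in\Z_p$ it is injective on the fibre of $\E$ over $[\zeta_p,z]$.
\item There is an infinite set of integers $n$ along which $\max_{i\le3pn}\delta_i\le n^{o(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (1) follows from (\ref{sep}), since $\Delta=z^2$ over $[\zeta_p,z]$.

Choose a multiple $z=O(i)$ of $p-1$ exceeding the slope of $\E_i$ on the circle $v(w)=1/(p-1)$. The points of index at most $i$ over $[\zeta_p,z]$ are classical \cite{Co1} and new at $p$. The curve is \'etale over $\W$ at them. (If such a point has tame conductor $N_0$, then a branch of level $N_0$ through it already accounts for its whole multiplicity at level $N$.) By strong multiplicity one they have distinct images in $\X$. So $y$ and $\Phi$ separate them, by (\ref{sep}). This proves (1).

By concavity, $\delta_i\le(p-1)v(\mathfrak{d}_i(w))$ for any $w$ with $v(w)=1/(p-1)$. We use this in two ways.

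First take $w=[\zeta_p,z]$ as above. By Sturm's bound, two distinct points of $\E_i$ over $w$ differ at a Hecke operator $T_M$ with $M=O(i)$ prime to $N$. The difference is a non-zero algebraic integer of degree $O(i^2)$, with conjugates of size at most $i^{O(i)}$. So its valuation is $O(i^4)$. Since $T_M\in T[[w]][U]$, formula (\ref{sep}) gives $\delta_i=O(i^4)$.

Second, in each class modulo $2p$ choose $i_1$ with $q_{i_1}$ maximal, and let $i=i_1+2pj$. Suppose $\mathfrak{d}_{i_1}$ does not vanish at $[\zeta_p,-(p-1)j]$. Then Lemma \ref{theta} shows that $q_i=q_{i_1}$, and that $\mathfrak{d}_i$ has the same valuation at $[\zeta_p,(p-1)j]$. By Weierstrass preparation there is therefore a finite set of $z_0\in\Cp$ such that
\[\delta_i\ll1+\max_{z_0}v(j-z_0).\]

Call $i$ exceptional if $\delta_i>(\log i)^2$. A large exceptional $i$ has $v(j-z_0)\gg(\log i)^2$ for some $z_0$. Two such indices $i<i'$ with the same $i_1$ and $z_0$ satisfy $\log i'\gg(\log i)^2$. Hence the set of $\log\log i$, for exceptional $i$, has arbitrarily long gaps. Take $3pn$ at the top of such a gap, and use $\delta_i=O(i^4)$ below the gap.
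\end{proof}

\subsection{A bound for the resolvent}\label{katz}
Let $E=E_{p-1}$. For each $j\ge0$ choose a basis of a complement to $E\,M_{h_{j-1}}(\Gamma_0(N),\OO)$ in $M_{h_j}(\Gamma_0(N),\OO)$, taking the whole space when $j=0$. For $b$ in this basis put $j(b)=j$. We use the following facts.

\begin{itemize}
\item The $\eta$-overconvergent forms of weight $h_0$ form a Banach space $M(\eta)$ with orthogonal basis $b/E^{j(b)}$, where $v_\eta(b/E^{j(b)})=-\eta j(b)$ \cite[\S2.6]{Ka}.
\item Give $M_k(\eta)=E^kM(\eta)$ the norm of $M(\eta)$. For $\eta<1/(p+1)$ the map $U:M_k(\eta)\to M_k(p\eta)$ is bounded independently of $k$ and $\eta$. This is Wan's estimate \cite[\S\S2--3]{Wa}.
\item Let $\mathbf{E}$ be the Eisenstein family with constant term $1$, shifted so that $\mathbf{E}(w)$ times a form of weight $h_0$ has weight $w$. Then $\mathbf{E}(q)/\mathbf{E}(q^p)$ is uniformly overconvergent on affinoids of $\W$ \cite[\S2.2]{CM}. Moreover the $\mathbf{E}(w_k)/E^k$ are uniformly bounded on a fixed strict neighbourhood of the ordinary locus (\cite[\S B4]{Co2}, \cite{KR}).
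\end{itemize}

Let $f_b$ be the projection of the family $\mathbf{E}\,b/E^{j(b)}$ to the $\rb$-part. Let $F(w,X)=\det(1-X\Phi)$ on the $\rb$-part. For a family $f$, with coefficient of $q$ denoted $a_1(f)$, define the entire series $G_f$ by
\[\sum_{\nu\ge0}a_1(\Phi^\nu f)X^\nu=G_f(w,X)/F(w,X).\]

Wan's estimate applies at integer weights. The next lemma carries it to all weights.

\begin{lemma}\label{schwarz}
Let $h$ be analytic on $\W$, with $|h|\le1$ and $v(h(w_k))\ge H$ for all $k\ge0$. Then $v(h(\xi(k,r)))\ge\beta(r)H$ for all $k$ and $r$.
\end{lemma}
\begin{proof}
We may assume $h\ne0$. The function $u(r)=\min_kv(h(\xi(k,r)))$ is non-negative and concave, and $u(r)\ge\min(H,1+r)$. The number of zeros in a disc is at least the sum of the numbers in any $p$ of its residue discs. So at each integer $r\ge0$ the left derivative of $u$ is at least $p$ times the right derivative. Hence $u$ is a concave function of $\beta\in(0,1)$, and the result follows.
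\end{proof}

\begin{proposition}\label{resolvent}
Fix a large integer $c'$. There is a constant $C$ with the following property. Let $t\in\Cp[w,y]$ have integral coefficients, and let $f=\Phi^{c'}tf_b$. Let $i>i_0$, and let $\xi=\xi(k,r)$, where either $r<0$, or $r\in\Z_{\ge0}$ and $p^r\le p^4i$. Put $s=s_i(\xi)$. Then the Gauss valuation of $G_f(\xi,X)/F(\xi,X)$ on the circle $|X|=p^s$ is at least
\[-Cs-\beta(r)p^{-c'}j(b).\]
\end{proposition}
\begin{proof}
We first work at a weight $w_k$. The two pullbacks of $E$ under a Hecke correspondence prime to $p$ are congruent modulo $p$. So $T_l(E^{k-j}b)$ and $E^{k-j}T_l(b)$, for $j=j(b)$, differ by an element of $M_k(\eta)$ of valuation at least $1-\eta-\eta j$. Hence $T_l$ has norm at most $1$. On the graded space for the norm it acts through the quotients $M_{h_j}/EM_{h_{j-1}}$ in characteristic $p$.

Take bases of the $\rb$-parts of these quotients, lift them, and project to the $\rb$-part. This gives a basis of the $\rb$-part which is orthogonal in both $M_k(\eta)$ and $M_k(p\eta)$. By the dimension formula in Theorem \ref{ghost}, its $\nu$th element has $j=(p+1)\nu/2m+O(1)$. In the corresponding orthonormal basis of $M_k(\eta)$, the $\nu$th row of $\Phi$ has valuation at least $(p-1)\eta j-O(1)$.

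Since $\Phi^{c'}$ maps $M_k(p^{-c'}\eta)$ to $M_k(\eta)$, we also have $v_\eta(f)\ge-p^{-c'}j(b)-O(1)$. Apply Serre's bound for the Fredholm resolvent \cite[\S6]{Se}, and let $\eta$ tend to $1/(p+1)$. We find that the coefficient of $X^\nu$ in $G_f(w_k,X)$ has valuation at least
\[H_\nu=(p-1)\nu^2/4m-O(\nu+1)-p^{-c'}j(b),\]
uniformly in $k$.

The coefficients of $G_f$ are bounded by $1$ on $\W$, because $q$-expansions and Hecke eigenvalues are. So Lemma \ref{schwarz} applies. Write $\beta=\beta(r)$, and note that $s\gg\beta i$. The Gauss valuation of $G_f$ on the circle is at least
\[\min_\nu(\beta H_\nu-\nu s)\ge-\frac{ms^2}{(p-1)\beta}-O(s)-\beta p^{-c'}j(b).\]
By Theorem \ref{ghost}, that of $F$ is at most $m(v(g_{i'}(\xi))-i's)+O(s)$ for every $i'>i_0$. Take $i'=2s/((p-1)\beta)+O(1)$. Lemma \ref{ghostsize} bounds this by $-ms^2/((p-1)\beta)+O(s)$.
\end{proof}

\section{Extending an idempotent}
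Fix an irreducible component $\CC$ of $\E$, and suppose that the union $\CC'$ of the other components is non-empty. Let $e$ be the meromorphic function equal to $1$ on $\CC$ and $0$ on $\CC'$. It acts as a meromorphic endomorphism of each module of forms of positive slope.

Let $M$ be a Hecke stable direct summand of finite rank. Put
\[\Res(M)=\prod(\phi-\phi'),\qquad\cl(M)=\sum\big(v(\phi-\phi')-\min(v(\phi),v(\phi'))\big),\]
where $\phi$ and $\phi'$ run over the eigenvalues of $\Phi$ on $eM$ and $(1-e)M$. The resultant is an analytic function of $w$, and $\Res(M)\,e$ is a regular endomorphism of $M$. The \emph{closeness} $\cl(M)$ is non-negative, and only pairs of equal slope contribute to it.

From now on $n$ tends to infinity in the set given by Lemma \ref{disc}. Put $d=\lceil(\log n)^2\rceil$. Let $L$ and $P$ be the least powers of $p$ exceeding $(\log n)^4$ and $p^3n$ respectively. For $i\le3pn$, only the $w_k$ with $k<P$ occur in $g_i$. In this section $k$ and $k'$ range over $[0,P)$.

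\subsection{Vertices}
Say that $J\in(i_0,3pn]$ is \emph{adapted to $k$} if $2(c_k-J)\equiv1\pmod L$.

\begin{lemma}\label{vertex}
Let $J$ be adapted to $k$. Suppose that $r_{k'}(w)\le\frac12+v(k-k')$ for all $k'\ne k$. Suppose also that $r_k(w)\le|c_k-J|/8$ or $\mu_J(k)=0$. Then $J$ is a vertex at $w$.
\end{lemma}
\begin{proof}
We may assume $v(w)\ge1$. In the formula for $v(g_i(w))$, replace $v(w-w_h)$ by $1$ for every $h\ge0$ with $\mu_J(h)=0$. This can only lower the points of the polygon, and it fixes the $J$th point. So it suffices to treat the modified polygon. We show that the sum of (\ref{second}) is positive over any interval $I\ni J$ of positive integers. Each $i$ equals $d_h$ for at least four $h$. So it is enough to show that the remaining $r_{k'}(w)$ with $c_{k'}\in I$ have sum less than $|I|$.

For $p^j\le L$, the distance from $J$ to $c_k+p^j\Z$ is $(p^j-1)/2$. So $I$ contains at most $2|I|/p^j$ elements of this class. For $L<p^j\le P$ it contains at most $|I|/p^j+1$ elements, and none unless $|I|\ge L/2$. The term $k'=k$ contributes at most $|I|/8$. The total is at most $\big(\frac12+\frac2{p-1}+\frac18+o(1)\big)|I|<|I|$.
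\end{proof}

Define affinoids and open discs
\[\Omega_k=\{v(w)\ge1,\ r_{k'}(w)\le v(k-k')\text{ for all }k'\ne k\},\qquad D_k=\{r_k(w)>d\}\subset\Omega_k.\]
For $k=0$ we replace $v(w)\ge1$ by $v(w)\ge1/L$. The $\Omega_k$ cover the disc $\W_n=\{v(w)\ge1/L\}$: given $w$, take $k$ with $r_k(w)$ maximal. Since $d'_k=pd_k+O(1)$, we can choose $J(k)\ge n$ adapted to $k$ such that $J(k)\le d_k$ or $J(k)>d'_k$. By Lemma \ref{vertex} it is a vertex throughout $\Omega_k$. Let $\mathscr{M}_k$ be the module over $\Omega_k$ of forms with indices in $(i_0,J(k)]$.

\subsection{Resultants on blocks}
Fix a class $\alpha$ modulo $L$. The integers adapted to the $k\equiv\alpha$, together with $i_0$, divide the indices into \emph{blocks} $B=(J,J']$ of length at most $L$. As $\alpha$ varies there are $O(n)$ blocks in all. Where $J$ and $J'$ are vertices, let $M_B$ be the module of forms with indices in $B$.

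Let $\gamma_B=\prod_k(w-w_k)^{\min_{i\in B}\epsilon_i(k)}$. Let $R_B$ be the resultant $\Res(M_B)$, formed with $\Phi/\gamma_B$ in place of $\Phi$. As $v(\gamma_B)\le s_i$ for $i\in B$, we have
\begin{equation}\label{pos}
v(R_B)\ge\cl(M_B)\ge0.
\end{equation}
The function $i\mapsto\epsilon_i(k)$ is non-constant on $B$ for only $O(L)$ values of $k$. So at Gauss points of circles in the halo,
\[v(R_B)\le m^2\sum_{i\in B}\delta_i+O(L^3)\le A_0,\]
for an integer $A_0=n^{o(1)}$ independent of $B$. Put $A=L^4A_0$.

For $k\equiv\alpha$, let $\rho_k$ be the minimum of $|c_k-J|/8$ over the ends $J\neq i_0$ of $B$. By Lemma \ref{vertex}, $R_B$ is defined on $\Omega_k\cap\{r_k\le\rho_k\}$. We have $\rho_k\ge(L-1)/16$ and $\sum_{k\equiv\alpha}1/\rho_k=O(\log n/L)$. Let $\lambda_k$ be the right derivative of $r\mapsto v(R_B(\xi(k,r)))$ at $r=d$.

\begin{lemma}\label{harnack}
\begin{enumerate}
\item $R_B$ has at most $A$ zeros on the union of $\{1/L\le v(w)<1\}$ and the sets $\Omega_k\setminus D_k$ with $k\equiv\alpha$.
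\item $v(R_B(\xi(k,r)))\le A$ for $k\equiv\alpha$ and integers $0\le r\le d$.
\item $\lambda_k>0$ for at most $A$ values of $k\equiv\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p^j\le L$ the point $\xi(k,j)$ depends only on $\alpha$. Let $u_j$ be the value of $v(R_B)$ there, and $u'_j$ its left derivative in $r$. By concavity and (\ref{pos}), $u_0,u'_0\le A_0$, and the derivative at $v(w)=1/L$ is at most $LA_0$.

The number $u'_j$ is the sum of the slopes of $v(R_B)$ into the residue discs at $\xi(k,j)$. Let $p^j<L$. The slope is non-negative for a disc containing no $w_{k'}$. There are $p-1$ \emph{side discs}, which contain some $w_{k'}$ but not $w_k$. By Lemma \ref{vertex}, inequality (\ref{pos}) holds for a distance $\frac12$ into these, so their slopes are at least $-2u_j$. The slope towards $w_k$ is thus at most $u'_j+2pu_j$. By induction, $u_j,u'_j\le(2p+2)^jA_0\le L^2A_0$ for $p^j\le L$.

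Let $z$ be the number of zeros in (1). The argument principle, with our bound for the side discs, gives $z+\sum\lambda_k\le L^3A_0$. Put $Q=z+\sum\max(0,\lambda_k)$. For $\log_pL\le r\le d$ the slope of $v(R_B(\xi(k,r)))$ is at most $Q$, so its value is at most $L^2A_0+dQ$. Since (\ref{pos}) holds as far as $r=\rho_k$, concavity gives $\lambda_k\ge-(L^2A_0+dQ)/(\rho_k-d)$. Therefore
\[Q\le L^3A_0+(L^2A_0+dQ)\,O(\log n/L).\]
As $d\log n/L\to0$, we obtain $Q\le2L^3A_0$. All three assertions follow.
\end{proof}

\subsection{Removing the poles}
Inside $D_k$ a number of slopes proportional to $k$ merge, and blocks are no longer available. We separate these sheets using the $\LL$-invariant. The relation between $\LL$-invariants and the merging of slopes is studied in \cite{Be,An}.

\begin{proposition}\label{poles}
There is a polynomial $t\in\Cp[w,y]$, of degree at most $n^{2/3}$ and Gauss norm $1$, such that $te$ is a regular endomorphism of $\mathscr{M}_k$ for every $k$.
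\end{proposition}
\begin{proof}
There are $\gg n^{4/3}$ coefficients, so it suffices to show that regularity imposes at most $n^{1+o(1)}$ linear conditions. On a summand $M$, regularity at a point imposes at most $(\mathrm{rank}\,M)^2$ times the order of vanishing of $\Res(M)$ conditions. Lemma \ref{harnack}(1) therefore deals with the points outside the $D_k$.

Put $L_1=L^2A=n^{o(1)}$. For a block $B$ belonging to the class of $k$, call $(B,k)$ \emph{good} if $\epsilon_i(k)$ is constant on $B$, $\rho_k\ge2L_1$ and $\lambda_k\le0$. At most $n^{1+o(1)}$ pairs are not good. For a good pair,
\begin{equation}\label{goodpair}
R_B\text{ has no zeros and }v(R_B)\le A\quad\text{on }\{d<r_k(w)\le L_1\}.
\end{equation}
Indeed, beyond a zero the slope would be at most $-1$, contradicting (\ref{pos}) at $r=2L_1$.

\smallskip
\emph{Step 1: pieces.} We split $\mathscr{M}_k$, over the open disc $r_k(w)>d-1$, into pieces of rank $n^{o(1)}$. Write $r=r_k(w)$. For $r\ge d-1$ and $k'\ne k$ we have $r_{k'}(w)=v(k-k')$. The sum of these over an interval of $\ell$ values of $k'$ is $\ell/(p-1)+O(\log n)$. Hence, for $i\le J(k)$,
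\begin{equation}\label{hole}
\sigma_i(w)=(p-1)i/2+O(\log n)+\epsilon_i(k)\,r,
\end{equation}
with an error term independent of $w$.

On any range of indices bounded by vertices, and on which $\epsilon_i(k)=0$, the slopes are constant. We split such a range into \emph{constant pieces}, one for each slope. Each lies in a block. If $J(k)\le d_k$, this decomposes all of $\mathscr{M}_k$. If $k\le20L_1$, we take the indices up to the first adapted integer beyond $d'_k$ as a single \emph{central piece}, and split the rest into constant pieces.

There remains the case $k>20L_1$ and $J(k)>d'_k$. By (\ref{hole}), an average of $\sigma_i$ over an interval starting at $d_k+1$ exceeds $(p-1)d_k/2+d/2$. An average over an interval ending at $d_k$ is at most $(p-1)d_k/2+O(\log n)$. So $d_k$ is a vertex for $r\ge d-1$, and likewise so is $d'_k$. Outside $(d_k,d'_k]$ we take constant pieces. Let $M$ be the module with indices in $(d_k,d'_k]$.

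At $w_k$ the module $M$ has a single slope $s=h_k/2+O(\log n)$, and all other slopes differ from $s$ by $\gg k$. Its fibre is therefore classical. It is too large to consist of $p$-old forms, so it contains a $p$-new form and $s=(h_k-2)/2$. A $p$-old form of this slope would have a partner of slope $s+1$, which does not occur. So the fibre is $p$-new, and $u=p^{-s}U$ satisfies $u^2=1$ on it. Thus
\[\LL=p\,(u-u^{-1})/(w-w_k)\]
is an endomorphism of $M$. On an eigenvector of slope $s'\ne s$ we have $v(\LL)=-|s'-s|-r$. If $s'=s$ then $v(\LL)\ge-r$.

Choose adapted integers $J_-<c_k<J_+$ at distance between $8L_1$ and $9L_1$ from $c_k$. They are vertices for $d-1\le r\le L_1$. In that range (\ref{hole}) gives the following. On $(d_k,J_-]$ we have $s_i<s$, and $s_i-r$ is constant. On $(J_+,d'_k]$ we have $s_i>s$, and $s_i+r$ is constant. On $(J_-,J_+]$ we have $|s_i-s|+r<5pL_1$.

So the values of $v(\LL)$ below $-5pL_1$, with their multiplicities, are the same at $\xi(k,d-1)$ and $\xi(k,L_1)$. The coefficients of the characteristic polynomial of $\LL$ at the corresponding vertices of its Newton polygon have equal norms at these two points. They therefore have constant absolute value on the open disc $r>d-1$, and this part of the Newton polygon is constant there. Hence $M$ splits into a \emph{central piece} of rank $O(L_1)$, where $v(\LL)\ge-5pL_1$, and \emph{necks} $M_\tau$, $\tau>5pL_1$, where $v(\LL)=-\tau$. For $r\le L_1$ the slopes of $M_\tau$ are $s\pm(\tau-r)$, and their indices lie in two blocks $B^\pm$.

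\smallskip
\emph{Step 2: bad pieces.} Call a piece \emph{bad} if it is central, or if it meets a block $B$ with $(B,k)$ not good. As $k$ varies there are at most $n^{1+o(1)}$ bad pieces. For any piece $M'$, concavity bounds the number of zeros of $\Res(M')$ in $D_k$ by the increase of $v(\Res(M'))$ from $\xi(k,d-1)$ to $\xi(k,d)$. Each slope changes by at most $1$. So this increase is at most $(\mathrm{rank}\,M')^2$ plus the closeness at $\xi(k,d)$. By (\ref{pos}) and Lemma \ref{harnack}(2) this is at most $n^{o(1)}$. Thus the bad pieces impose at most $n^{1+o(1)}$ conditions.

\smallskip
\emph{Step 3: $e$ is regular over $D_k$ on the other pieces.} For a constant piece in a good block $B$, the function $R_B$ is analytic on all of $D_k$. It has $\lambda_k\le0$ zeros there, that is, none.

Now let $M_\tau$ be a neck with both blocks good. By (\ref{goodpair}), $e$ is regular for $d<r\le L_1$. Let $\Psi$ be $(1+y)\LL$ times a constant of valuation $\tau$, so that its eigenvalues are units. Its characteristic polynomials on $eM_\tau$ and $(1-e)M_\tau$ have coefficients bounded by $1$ on $D_k$. They are therefore constant modulo $p^{L_1-d}$ on the disc $D'=\{r\ge L_1\}$.

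If $e$ has a pole in $D'$, these polynomials have a common root $\psi$ at that point. Their degrees are at most $2mL$, and $2mL(A+1)<L_1-d$. So, for each of them, the number of roots congruent to $\psi$ modulo $p^{A+1}$ is constant on $D'$. These roots define non-zero direct summands of $eM_\tau$ and $(1-e)M_\tau$ over $D'$.

On each summand $\det U$ is a unit, so it has constant valuation. Evaluating at $w_k$ shows that the average slope is $s$. At a point with $r=L_1$, each summand therefore has an eigenvector of slope $s-(\tau-L_1)$. For these two eigenvectors $v(u^{-2})>A+1$, and $\Psi$ is a common scalar multiple of $\Phi(1-u^{-2})$. Hence $\cl(M_{B^-})\ge A+1$. This contradicts (\ref{pos}) and (\ref{goodpair}).
\end{proof}

\subsection{Approximation by Hecke operators}
Call $x\in\E$ \emph{depleted} if $f_x=\sum_{(M,N)=1}T_M(x)q^M$, with $T_p=U$, is an overconvergent form of tame level $N$.

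\begin{proposition}\label{extend}
Fix a circle $\Gamma=\{v(w)=\text{const}\}$ in the halo. There are $c\in\Z_{>0}$ and $\varepsilon>0$, independent of $n$, with the following property. Let $t$ be as in Proposition \ref{poles}. Then there are finitely many functions $b_0,b_1,\dots$ on $\X\times\W_n$, with $v(b_j)\ge-o(n)$ uniformly in $j$, such that
\[v\Big(t(x)e(x)\Phi(x)^c-\sum_jb_j(x)\Phi(x)^j\Big)\ge\varepsilon n-v(U(x))\]
for every depleted $x\notin\CC\cap\CC'$ over $\Gamma$ of index at most $n$.
\end{proposition}
\begin{proof}
Let $x$ be such a point, of weight $w$ and slope $s$. Write $g=f_x/\mathbf{E}(w)=\sum_bx_b\,b/E^{j(b)}$, with integral $x_b$. For some $\eta>0$ depending only on $\Gamma$, the operator $\mathbf{E}^{-1}U\mathbf{E}$ is uniformly bounded from $M(\eta)$ to $M(p\eta)$. So $v_{p\eta}(g)\ge v_\eta(g)-s-O(1)$. Concavity in $\eta$ gives $pv_\eta(g)\ge v_{p\eta}(g)$. Therefore
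\begin{equation}\label{decay}
v(x_b)\ge\eta j(b)-s-O(1).
\end{equation}

Choose $c'$ as in Proposition \ref{resolvent}, with $p^{-c'}\le\eta/2$, and let $c>c'+C$. Let $\pr_k$ be the projection onto $\mathscr{M}_k$. By Proposition \ref{poles},
\[H_{k,b}=a_1(te\,\Phi^c\pr_kf_b)\]
is analytic on $\Omega_k$.

We estimate the contribution of one slope $s'$ to $H_{k,b}$, at a point $\xi(k,r)$ allowed in Proposition \ref{resolvent}. Put $f=\Phi^{c'}tf_b$. Up to sign, the contribution is the sum of the residues of $X^{c'-c-1}(G_f/F)\,dX$ at those poles on $|X|=p^{s'}$ which belong to $\CC$. Rescale this circle to have radius $1$. On it, $F$ is a unit times $QQ'$, where $Q$ and $Q'$ are the monic polynomials belonging to $\CC$ and $\CC'$. Their resultant is an integral combination of $Q$ and $Q'$. Its valuation is a closeness, so it is at most $A$ if $r<0$ or $r$ is an integer at most $d$. The contribution then has valuation at least
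\begin{equation}\label{term}
(c-c'-C)s'-\beta(r)p^{-c'}j(b)-A.
\end{equation}
In particular, on circles in the halo,
\begin{equation}\label{onhalo}
v(H_{0,b})\ge-v(w)\,p^{-c'}j(b)-A.
\end{equation}

For $k\ne k'$, the Shilov boundary of $\Omega_k\cap\Omega_{k'}$ consists of points $\xi(k,r)$ with $r\in\Z_{\ge0}$ and $p^r\le P$. The difference $H_{k,b}-H_{k',b}$ involves only indices greater than $n$, whose slopes there are $\gg n$. So by (\ref{term}) we can fix $c$ such that
\[v(H_{k,b}-H_{k',b})>n\quad\text{on }\Omega_k\cap\Omega_{k'}\quad\text{whenever }j(b)\le n.\]
On a closed disc, the sheaf of functions of valuation greater than $n$ has vanishing $H^1$ (\cite{vdP}; this is the Mittag-Leffler decomposition). So for $j(b)\le n$ there is an analytic function $H_b$ on $\W_n$ with $v(H_b-H_{k,b})>n$ on every $\Omega_k$. Apply (\ref{onhalo}) on the circle $v(w)=1/L$. The maximum principle gives
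\[v(H_b)\ge-n/L-A=-o(n)\quad\text{on }\W_n.\]

The projection of $\sum_bx_b\mathbf{E}(w)\,b/E^{j(b)}$ to the $\rb$-part is $f_x$. Hence
\[t(x)e(x)\Phi(x)^c=\sum_bx_bH_{0,b}(w).\]
By (\ref{decay}) and (\ref{onhalo}), the terms with $j(b)>n$ have valuation at least $\eta n/2-s-o(n)$.

The $q$-expansions of the $b/E^{j(b)}$ with $j(b)\le n$ are linearly independent in characteristic $p$. So they have a dual basis $\ell_b$ of finite $\OO$-linear combinations of $q$-coefficients. By (\ref{decay}), $v(\ell_b(g)-x_b)\ge\eta n-s-O(1)$. Thus $\sum_{j(b)\le n}H_b(w)\ell_b(g)$ is an approximation of the required quality, with $\varepsilon=\eta/3$. Finally, each $q$-coefficient of $g$ is the value at $x$ of an element of $T[[w]][U]$ independent of $x$. Substitute $U=\Phi/(1+y)$ and collect powers of $\Phi$.
\end{proof}

\section{Irreducible components}
For an irreducible component $S$ of $\X$, put $Z_S=Z\cap(S\times\W)$.

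\subsection{Accumulation of sheets}\label{sheets}
The points of $\E$ over a circle in the halo map into a fixed affinoid of $Z$. Indeed, the characteristic polynomial of $t_\nu$ on $\E_i$ has degree at most $m$ and is defined over $K$. Its non-leading coefficients have norm less than $1$ on the circle. By discreteness of the valuation, these norms are bounded away from $1$ uniformly in $i$.

\begin{lemma}\label{recur}
For $h\in T$, let $\tr_i(h)$ be its trace on the forms of index $i$ over the halo. As the positive integer $j$ tends to $0$ $p$-adically, $\tr_{i+2j}(h)\to\tr_i(h)$ uniformly on each circle $v(w)=\nu\le1/(p-1)$.
\end{lemma}
\begin{proof}
The difference is bounded by $1$. By Lemma \ref{theta} it tends to $0$ at $[\zeta,0]$ for each $\zeta\ne1$. Fix $u$, and put $\Pi=((1+w)^{p^u}-1)/w$. The difference is $\Pi h'$ plus an interpolating polynomial which tends to $0$. Now $v(\Pi)$ tends to $0$ as $v(w)\to0$, equals $u$ at $v(w)=\frac12$, and is $u-O(1)$ at $v(w)=\nu$. By concavity $v(\Pi h')\ge(1-2\nu)u-O(1)$ on our circle. As $u$ is arbitrary, the lemma follows.
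\end{proof}

Let $\X^\circ$ be the locus where $(y,\Delta):\X\to\mathbb{A}^2$ is \'etale. Over it, $Z$ is smooth with local coordinates $(y,w)$. By Sard's theorem, on the complement of $\X^\circ$ in a fixed affinoid, $y$ takes finitely many values on a general fibre of $\Delta$. By Lemma \ref{disc}(1), it follows that for all large $i$ every component of $\E_i$ has a point over $\X^\circ$. Among these large $i$ fix $i_1$ with $q=q_{i_1}$ maximal.

A non-zero bounded function on $0<v(w)\le\frac12$, defined over a finite extension of $\Q_p$, has finitely many zeros. So all but finitely many $\zeta\neq1$ are \emph{admissible}, by which we mean the following. Over a small disc of weights $[\zeta,z]$ about $z=0$, the curve $\E_{i_1}$ consists of $q$ sections $x_a(z)$. On them $y$ has distinct values and non-zero derivatives at $z=0$.

Let $\zeta$ be admissible of order $p^u$, and let the positive integer $j$ be $p$-adically small. By Lemma \ref{recur} and the maximality of $q$, the curve $\E_{i_1+2p^uj}$ also consists of $q$ sections $x_{a,j}$ over a fixed small disc. As maps to $\X$, they converge uniformly to the $x_a$ as $j\to0$. By Lemma \ref{theta},
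\begin{equation}\label{cross}
x_{a,j}(z_j)=x_a(-z_j)\ \text{ in }\X,\qquad z_j=(p-1)j.
\end{equation}

\begin{proposition}\label{senirr}
Let $\CC$ be an irreducible component of $\E$. It maps into a unique irreducible component $S$ of $\X$, and $Z_S$ is irreducible.
\end{proposition}
\begin{proof}
Let $\mathscr{A}$ be a component of $\E_{i_1}$ contained in $\CC$. It has points at which $\X$ and $Z$ are smooth. So $S$ is unique, and $\mathscr{A}$ maps into a unique component $Z_1$ of $Z_S$.

Let $\zeta$ be admissible, and let $x_a$ be a section in $\mathscr{A}$. For small $j$ the section $x_{a,j}$ lies in $Z_1$, since it approaches $x_a$ near a smooth point of $Z$. The involution $\iota_\zeta:1+w\mapsto\zeta^2/(1+w)$ preserves $Z_S$. By (\ref{cross}) it sends infinitely many points of the section $x_a$ into $Z_1$, hence the whole section. By uniqueness $\iota_\zeta Z_1=Z_1$.

These involutions generate all the maps $1+w\mapsto\zeta(1+w)^{\pm1}$, which act transitively on the fibres of $Z_S\to S$. Over any affinoid of $S$, the space $Z_S$ is a disjoint union of finite covers. So the image of $Z_1$ is an analytic subset of dimension $2$, and equals $S$. Hence $Z_1=Z_S$.
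\end{proof}

\subsection{Propagation of smallness}
We need a form of the two constants theorem.

\begin{lemma}\label{twoconst}
Let $Y$ be an irreducible closed analytic subspace of an open polydisc, and let $V,V'$ be non-empty affinoid opens of $Y$. There are an affinoid open $V''\supset V\cup V'$ and $\lambda>0$ such that $|h|_{V'}\le|h|_V^\lambda$ whenever $|h|_{V''}\le1$.
\end{lemma}
\begin{proof}
Pass to the normalisation, which is connected. Then $V$ and $V'$ lie in one connected component $Y_0$ of the preimage of a large closed polydisc. Let $V''$ be the preimage of a strictly larger one. Choose a finite surjection $\pi$ from $V''$ to a closed unit polydisc. The set $Y_0$ specialises to a single point of the reduction of $V''$. So, after a translation, $\pi(Y_0)$ lies in the polydisc $B_r$ of some radius $r<1$. We may assume that $0\in\pi(V)$ and that $\pi$ is \'etale over $0$. Let $Y_1$ be the connected component of $\pi^{-1}(B_r)$ containing $Y_0$.

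Pull back to the generic line $z\mapsto(z\theta_1,z\theta_2,\dots)$, over the completion of $\Cp(\theta_1,\theta_2,\dots)$ for the Gauss norm, and normalise. We claim that the curve so obtained from $Y_1$ is connected. An idempotent $e_1$ on it selects some of the sheets of $Y_1$ near $0$. For $h\in\OO(Y_1)$, the sum of $h$ over these sheets is a power series whose restriction to the generic line converges for $|z|\le r$. It therefore converges on $B_r$. By trace duality $e_1$ lies in the fraction field of $\OO(Y_1)$, so it is $0$ or $1$. This proves the claim.

Now $v(h)$ is non-negative and superharmonic on the curve over $|z|<1$. It is at least $-\log_p|h|_V$ at a fixed point over the Gauss point of a small disc. By the minimum principle \cite{Th}, it is at least a fixed positive multiple of this at the points of our connected curve over the Gauss point of $|z|\le r$. These points map onto the Shilov boundary of $Y_1$.
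\end{proof}

Fix an admissible $\zeta$, and let $\Gamma$ be the circle $v(w)=v(\zeta-1)$. Call a sequence of functions, indexed by $n$, \emph{negligible} on a sequence of sets if its valuation there is $\gg n$.

\begin{proposition}\label{propagate}
Let $\CC$ and $S$ be as in Proposition \ref{senirr}, and let $\theta>0$. Let $h_n$ be functions on $\X\times\W_n$ with $v(h_n)\ge-o(n)$. Suppose that $h_n$ is negligible on the points of $\CC$ over $\Gamma$ with index in $[\theta n,2\theta n]$. Then $h_n$ is negligible on every affinoid of $Z_S$.
\end{proposition}
\begin{proof}
Write $y_{a,j}=y\circ x_{a,j}$ and $y_a=y\circ x_a$. By (\ref{cross}), the function $y_{a,j}(z)-y_a(-z)$ vanishes at $z_j$. As $j\to0$ it tends to a function with a simple zero at $0$. So for small $j\ne j'$,
\[v\big(y_{a,j'}(z_j)-y_{a,j}(z_j)\big)=v(j-j')+O(1).\]
These functions are bounded by $1$. By concavity, at the Gauss point of any fixed smaller disc we have
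\begin{equation}\label{spacing}
v(y_{a,j}-y_{a,j'})\ll1+v(j-j').
\end{equation}

Choose $z_*$ near $0$ with every $x_a(z_*)$ over $\X^\circ$. Near $x_a(z_*)$, the surface $Z$ contains a bidisc $\mathscr{B}_a$ in the coordinates $(y,z)$. Let $\mathscr{B}'_a$ be obtained by dividing its $y$-radius by $p$. Shrink the $z$-disc, and choose $u_0$, so that $x_{a,j}$ lies in $\mathscr{B}'_a$ over the $z$-disc whenever $p^{u_0}\mid j$.

Let $n'=\lfloor\theta'n\rfloor$, with $\theta'>0$ small. Take $qn'$ consecutive multiples $j$ of $p^{u_0}$ whose sections have index in $[\theta n,2\theta n]$. For each of them $\CC$ contains some $x_{a,j}$. So one value of $a$ occurs for $n'$ values of $j$, and $\mathscr{B}_a\subset Z_S$.

Divide $h_n$ on $\mathscr{B}_a$ by the product of these $n'$ factors $y-y_{a,j}$. By Lagrange interpolation and (\ref{spacing}), the valuation of the remainder is at least that of $h_n$ on the sections, minus $O(n')$. So the remainder is negligible if $\theta'$ is small enough. The other term has valuation at least $n'-o(n)$ on $\mathscr{B}'_a$. Thus $h_n$ is negligible on $\mathscr{B}'_a$. There are finitely many choices of $a$, so Proposition \ref{senirr} and Lemma \ref{twoconst} finish the proof.
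\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Every irreducible component of $\E$ has Zariski dense image in a unique irreducible component of $\X$. This defines a bijection between the irreducible components of $\E$ and those of $\X$, or equivalently those of $\mathrm{Spec}\,\T$.
\end{theorem}
\begin{proof}
The map is defined by Proposition \ref{senirr}. Density follows from Proposition \ref{propagate}, applied to a constant sequence. Classical eigenforms of level $N$ are dense in $\mathrm{Spec}\,T$, and each has a refinement of positive slope. So the map is surjective.

For injectivity, suppose that distinct components $\CC$ and $\CC_2$ map to $S$. They are also components of the eigencurve of tame level $N^2$, and by equidimensionality $S$ is a component of $\X$ at that level. At level $N^2$ all their points are depleted: take a normalised eigenform of level $N$ and remove its Euler factors at $N$. We now work at level $N^2$, and apply Proposition \ref{extend} to $\CC$ and the circle $\Gamma$.

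The slope $s$ of a point over $\Gamma$ is comparable to its index, and all these points lie in a fixed affinoid of $Z$. We claim that $b_0,\dots,b_c$ are negligible on every affinoid of $Z_S$. Suppose that $b_0,\dots,b_{j-1}$ have valuation at least $\varepsilon'n$ at the points of $\CC$ and $\CC_2$ over $\Gamma$. At a point $x\in\CC_2\setminus\CC$ of index at most $n$ we have $e(x)=0$, so
\[v(b_j(x))\ge\min\big(\varepsilon n-(j+1)s,\ \varepsilon'n-js,\ s-o(n)\big).\]
By continuity the bound also holds at points of $\CC_2\cap\CC$. For small $\theta$ it is $\gg n$ on indices in $[\theta n,2\theta n]$. Proposition \ref{propagate}, applied to $\CC_2$, proves the claim for $b_j$. The claim follows by induction, since $c$ does not depend on $n$.

Now take $x\in\CC\setminus\CC'$, so that $e(x)=1$. The same computation gives, for some $\varepsilon'>0$,
\[v(t(x))\ge\min\big(\varepsilon n-(c+1)s,\ \varepsilon'n-cs,\ s-o(n)\big).\]
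By Proposition \ref{propagate} applied to $\CC$, the polynomial $t$ is negligible on a fixed bidisc in $Z_S$ with coordinates $(y,w)$. But $t$ has Gauss norm $1$ and degree at most $n^{2/3}$. So its valuation at the Gauss point of this bidisc is $O(n^{2/3})$. This is a contradiction.
\end{proof}

\section{Applications}

\begin{corollary}
Let $f$ and $g$ be cuspidal eigenforms on $\Gamma_0(N)$ with residual representation $\rb$, and choose a refinement of positive slope of each. These refinements lie on a common irreducible component of the eigencurve if and only if $f$ and $g$ lie on a common irreducible component of $\mathrm{Spec}\,\T$. In particular, if $f$ is not ordinary, its two refinements lie on the same irreducible component.
\end{corollary}
\begin{proof}
The adjoint Bloch--Kato Selmer group of $f$ vanishes \cite{NT}. So the fixed determinant deformation space is smooth of dimension $2$ at $f$ \cite{Ki}, and $f$ lies on only one component of $\X$. The same holds for $g$. Now apply Theorem \ref{main}.
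\end{proof}

\begin{corollary}
Let $l\nmid Np$ be prime. The non-ordinary $l$-new irreducible components of the $\rb$-eigencurve of tame level $\Gamma_0(Nl)$ correspond bijectively to the irreducible components of the big Hecke algebra of level $Nl$ which do not come from level $N$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} at levels $N$ and $Nl$.
\end{proof}

\begin{remark}
The theorems of \cite{N1,N2,Pa} produce an $l$-new family separately through each level raising point. In our setting, the last corollary says that all non-ordinary $l$-new families lying over one component of the Hecke algebra are parts of a single irreducible curve.
\end{remark}

\end{document}
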